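\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Entire functions algebraic over the ring of $E$-functions}
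\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ritt showed that an entire function satisfying an algebraic equation whose coefficients are exponential sums is itself an exponential sum. We prove the same statement for Siegel's $E$-functions. In particular, an entire quotient of two $E$-functions is an $E$-function, as conjectured by Jossen, and so is an entire root of an $E$-function. We deduce that the differential systems solved by $E$-functions lift through central isogenies, and that any two $E$-functions have a greatest common divisor.
\end{abstract}
\maketitle

\section{Introduction}
Fix an embedding $\Qb \subset \CC$. An \textit{$E$-function} is a series $f= \sum_{j \geq 0} a_j z^j/j! \in \Qb[[z]]$ that is holonomic, meaning that it is killed by a non-zero operator in $\Qb(z)[d/dz]$, and for which there is a constant $C$ such that, for all $j$,
\begin{itemize}
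\item every Galois conjugate of $a_j$ has absolute value at most $C^{j+1}$; and
\item $a_0, \ldots, a_j$ have a common denominator at most $C^{j+1}$.
\end{itemize}
The $E$-functions are entire functions of exponential type, and they form a ring $\EE$. Siegel introduced them in order to extend the Lindemann--Weierstrass theorem, and one expects them to share the structural properties of the exponential sums $\sum c_i e^{\omega_i z}$. Three such properties are due to Ritt: exponential sums have a factorization theory (\cite{ritt:factor}), an entire quotient of two of them is another (\cite{ritt:zeros}), and so is an entire root of a monic polynomial having them as coefficients (\cite{ritt:algebraic}). Shields (\cite{shields}) treated quotients when the $c_i$ are allowed to be polynomials.

Jossen has conjectured that the quotient theorem holds in $\EE$: \textit{if $f$ and $g \neq 0$ are $E$-functions and $f/g$ is entire, then $f/g$ is an $E$-function.} This is the first part of a two-part conjecture recorded by Fischler and Rivoal (\cite{fischler-rivoal}). They prove a special case, obtain partial results on $E$-functions all of whose zeros have the same multiplicity, and discuss a conjectural factorization theory. To our knowledge the general case has remained open. The first difficulty is that quotients and roots of holonomic functions are almost never holonomic, so that a differential equation has to be extracted from the bare absence of singularities. The second is to control denominators.

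Our main result settles the question for arbitrary algebraic equations.
\begin{thm}\label{mainintro}
An entire function that is algebraic over $\EE$ is an $E$-function.
\end{thm}
\begin{cor}\label{introcor}
Let $f$ and $g$ be non-zero $E$-functions.
\begin{enumerate}
\item If $f/g$ is entire, then it is an $E$-function.
\item If the multiplicity of every zero of $f$ is divisible by $m$, then $f$ is the $m^{th}$ power of an $E$-function.
\item The fraction field of $\EE$ is algebraically closed in the field of meromorphic functions on $\CC$.
\end{enumerate}
\end{cor}
The first two parts are special cases of the theorem. For the third, if $h$ is meromorphic and $\sum_{i=0}^d f_i h^i=0$ with $f_i \in \EE$ and $f_d \neq 0$, then $f_d h$ is integral over $\EE$ and therefore has no poles.

The proof has an analytic half and an arithmetic half, both starting from Andr\'{e}'s structure theorem for the differential equations of $E$-functions (\cite{andre:gevrey}). An entire function $h$ algebraic over $\EE$ is a rational function on a finite cover of the Picard--Vessiot torsor of such an equation. In \S \ref{holonomy} we show that on a sector of opening greater than $\pi$ it involves only finitely many exponentials. (The use of such sectors goes back to \cite{ritt:algebraic}.) This makes the branch locus of the cover and the polar locus of $h$ stable under the exponential tori, and a form of Ramis's density theorem then shows that both are empty. The cover is thus, geometrically, an isogeny of algebraic groups, and $h$ is holonomic. In \S \ref{lifting} we carry arithmetic information through this isogeny. A cover of a $p$-adic disc with solvable group of order prime to $p$ splits, so radii of convergence can shrink at only finitely many primes. We pass between radii and denominators by adapting the arguments of Bombieri and Andr\'{e} for $G$-functions (\cite{andre:G}, \cite{dgs}). The $p$-adic theory of the equations of $E$-functions was begun in \cite{andre:gevrey} and developed by Manjra and Remmal (\cite{manjra-remmal}).

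We give two further applications. Corollary \ref{isogeny} shows that systems solved by $E$-functions lift through central isogenies; for instance, the spin system attached to an orthogonal one is again solved by $E$-functions. This is a counterpart of Wintenberger's lifting theorem for $\ell$-adic representations (\cite{wintenberger}). Corollary \ref{gcd} shows that greatest common divisors exist in $\EE$, so that irreducible $E$-functions are prime.

We do not prove the second part of Jossen's conjecture, according to which two $E$-functions with even one common zero have a common factor that is not a unit. That is a transcendence statement about individual complex numbers, and our arguments do not reach it. Nor do we treat Siegel's original definition, in which $C^{j+1}$ is replaced by $O_{\varepsilon}(j!^{\varepsilon})$ and which is expected to give the same ring.

\subsection{Notation}\label{notation}
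We write $\theta= z \frac{d}{dz}$. Let $\mc{M}$ be the field of meromorphic functions on the Riemann surface of $\log z$, and let $\mu$ be its monodromy automorphism $u(z) \mapsto u(e^{2\pi i}z)$. An element of $\mc{M}$ that is fixed by $\mu$ and algebraic over $\CC(z)$ is a rational function. The letter $C$ denotes a constant that may change from line to line.

We use Picard--Vessiot theory as in \cite[Chapter 1]{vdps}. Recall that if $\mc{R}$ is the Picard--Vessiot ring of a system over $\CC(z)$ or $\Qb(z)$, with differential Galois group $G$, then $\Spec \mc{R}$ is a $G$-torsor over that field. In particular, $\mc{R}$ is a regular domain, and its only $G$-stable ideals are $0$ and $\mc{R}$. The formation of $G$ commutes with the extension of constants from $\Qb$ to $\CC$ (\cite[Proposition 1.3.2]{katz}).

\section{Holonomy}\label{holonomy}
In this section we show that an entire function algebraic over $\EE$ satisfies a linear differential equation, and we locate the other solutions of that equation. It is convenient to name the systems from which we start.
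\begin{defn}\label{admissible}
A system $\theta Y= AY$ with $A \in M_n(\Qb[z])$ is \textit{admissible} if it has
\begin{enumerate}
\item a fundamental matrix $F z^{\Gamma}$, where $F$ and $z^aF^{-1}$ belong to $M_n(\EE)$ for some integer $a \geq 0$, and $\Gamma \in M_n(\Qb)$ has rational eigenvalues; and
\item a formal fundamental matrix $\widehat{H} z^{\Gamma'} e^{\Delta z}$, where $\widehat{H} \in \GL_n(\CC((1/z)))$, the matrix $\Delta \in M_n(\Qb)$ is diagonal, and $\Gamma'$ is a constant matrix with rational eigenvalues commuting with $\Delta$.
\end{enumerate}
\end{defn}
\begin{thm}[Andr\'{e}; Th\'{e}or\`{e}mes 4.2 and 4.3 of \cite{andre:gevrey}]\label{andre}
Every $E$-function is the first coordinate of a solution of an admissible system.
\end{thm}
Andr\'{e}'s statement is that every $E$-function is killed by an operator with no singularity in $\CC^\times$, with a basis of solutions $(F_1, \ldots, F_n)z^{\Gamma}$, $F_i \in \EE$, at the regular singular point $0$, and with a formal basis at $\infty$ of the shape in (2). Written as a monic polynomial in $\theta$, this operator has coefficients in $\Qb[z]$, and we take its companion system. By the Wronskian equation, $\det F$ is a monomial times the exponential of a polynomial. Being an $E$-function, it equals $cz^ae^{bz}$ with $b, c \in \Qb$, which gives the condition on $F^{-1}$.

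From now until the end of \S \ref{denominators} we fix a non-zero entire function $h$ and an equation
\begin{equation}\label{algeq}
f_d h^d+ \cdots + f_1 h+ f_0=0, \qquad f_i \in \EE, \quad f_d \neq 0.
\end{equation}
The Taylor coefficients of $h$ are algebraic, because the Puiseux series over $\Qb$ form an algebraically closed field. Moreover, $h$ has exponential type. Indeed, $f_d h$ does, being a root of a monic polynomial over $\EE$, and an entire quotient of functions of exponential type has exponential type (\cite[Chapter I]{levin}).

Direct sums of admissible systems are admissible, so we can fix an admissible system $\theta Y=AY$ whose Picard--Vessiot ring $\mc{R}= \CC(z)[Y, \det Y^{-1}] \subset \mc{M}$ contains all the $f_i$. Let $N$ be a common denominator of the eigenvalues of $\Gamma$ and $\Gamma'$, and let $\Lambda \subset \CC$ be the group generated by the entries of $\Delta$. Adding summands of rank one and two, we may assume that $\mc{R}$ contains $z^{1/N}$, $\log z$, and $e^{\omega z}$ for all $\omega \in \Lambda$. Set
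\[
\mc{K}= \Frac \mc{R}, \qquad \mc{L}= \mc{K}(h) \subset \mc{M}.
\]
Let $G$ be the differential Galois group of $\mc{K}/\CC(z)$, and let $\mc{S}$ be the integral closure of $\mc{R}$ in $\mc{L}$, which is finite over $\mc{R}$.

\subsection{Wide sectors}
The only possible non-zero slope at $\infty$ of the equation satisfied by $\widehat{H}$ is $1$. Hence $\widehat{H}$ is Borel summable in every direction $\arg z= \varphi$ outside a discrete set (\cite[Chapter 7]{vdps}). Call $\varphi$ \textit{generic} if it lies outside this set and if $\re(\omega e^{i \varphi}) \neq 0$ for all non-zero $\omega$ in the $\Q$-span $\Lambda_{\Q}$ of $\Lambda$. This excludes only countably many $\varphi$.

Fix a generic $\varphi$. The Borel sum $H$ is asymptotic to $\widehat{H}$ on a sector slightly larger than
\[
\Sigma= \{ z: |\arg z- \varphi| \leq \beta\}, \qquad \text{for some } \beta \in (\pi/2, \pi),
\]
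and $Hz^{\Gamma'}e^{\Delta z}$ is a fundamental matrix of our system. Let $k_{\varphi}$ be the field generated over $\CC$ by $z^{1/N}$, $\log z$, and the entries of $H$. It is a differential field, and
\[
\mc{K}= k_{\varphi}(e^{\omega z}: \omega \in \Lambda).
\]
Borel summation is a ring homomorphism. So a non-zero polynomial in the generators of $k_{\varphi}$ is a sum of terms $z^{j/N} (\log z)^l S_{j,l}$, with $0 \leq j<N$, in which the $S_{j,l}$ are Borel sums of Laurent series that are not all zero. It follows that every element of $k_{\varphi}^\times$ is asymptotically equal on $\Sigma$ to some $cz^{\alpha}(\log z)^l$ with $c \neq 0$.

We now work in the field of germs at infinity of meromorphic functions on $\Sigma$. A monic separable polynomial over $k_{\varphi}$ has holomorphic coefficients and nowhere vanishing discriminant on the simply connected set $\Sigma \cap \{|z| \geq R\}$, for $R$ large, and so it splits there. The field of germs therefore contains an algebraic closure $\bar{k}$ of $k_{\varphi}$. Every $c \in \bar{k}^\times$ is holomorphic and satisfies $|z|^{-C} \leq |c(z)| \leq |z|^C$ for large $z \in \Sigma$. Let
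\[
\mc{P}= \sum_{\omega \in \Lambda_{\Q}} \bar{k} \cdot e^{\omega z}.
\]
In a non-trivial finite sum of this kind one term dominates near the ray $\arg z= \varphi$, so $\mc{P}$ is the group algebra of $\Lambda_{\Q}$ over $\bar{k}$.

\begin{lemma}\label{degree}
Let $u$ be a non-zero germ algebraic over $\Frac \mc{P}$. There is a unique $\omega(u) \in \Lambda_{\Q}$ such that
\[
\log |u(z)|= \re(\omega(u) z)+ O(\log |z|)
\]
for large $z$ in some open sector containing the ray $\arg z= \varphi$. The function $w(u)= -\re(\omega(u)e^{i\varphi})$ is a valuation on the field of such germs, for which $\mc{P}$ is dense.
\end{lemma}
\begin{proof}
Uniqueness is clear, and so is existence for $u \in \mc{P}$. In general, write $\sum a_j u^j=0$ with $a_j \in \mc{P}$ and $a_0 \neq 0$. Far out in a thin sector around the ray, the non-zero $a_j$ do not vanish, so $u$ has no zeros or poles. At each point there, two of the terms $a_ju^j$ have absolute values in bounded ratio. Thus at each point the estimate holds, with a uniform constant, for some $\omega$ in the finite set of quotients $(\omega(a_j)-\omega(a_l))/(l-j)$. As $\varphi$ is generic, after shrinking the sector the closed subsets corresponding to distinct $\omega$ are disjoint. By connectedness only one of them occurs.

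It is clear that $w$ is a valuation. On $\Frac \mc{P}$ its value group is a divisible subgroup of $\mathbb{R}$, and its residue field is $\bar{k}$, which is algebraically closed of characteristic zero. A finite extension of the completion of $\Frac \mc{P}$ therefore has degree $ef=1$. Hence $\Frac \mc{P}$ is dense in any algebraic extension. Finally, $\mc{P}$ is dense in $\Frac \mc{P}$, by expanding in geometric series.
\end{proof}

The next lemma is the main analytic step.
\begin{lemma}\label{finite}
The germ of $h$ belongs to $\mc{P}$.
\end{lemma}
\begin{proof}
For a holomorphic germ $u$ of exponential type on $\Sigma$, let
\[
I_u(\psi)= \limsup_{r \to \infty} \frac{1}{r} \log |u(re^{i \psi})|, \qquad |\psi- \varphi| \leq \beta,
\]
be its indicator function. Choose $\tau \geq 0$ with $I_h \leq \tau$, and set
\[
\mc{B}= \{\omega \in \CC: \re(\omega e^{i \psi}) \leq \tau \text{ whenever } |\psi- \varphi| \leq \beta\}.
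\]
Because $\beta> \pi/2$, this set is \textit{bounded}: its elements satisfy $|\omega| \cos(\pi- \beta) \leq \tau$.

We claim that if $u$ is moreover non-zero and algebraic over $\Frac \mc{P}$, and if $I_u \leq \tau$, then $\omega(u) \in \mc{B}$. The indicator $I$ of $ue^{-\omega(u)z}$ vanishes near $\varphi$, and it suffices to show that $I \geq 0$. Suppose $I(\psi)<0$, say with $\psi> \varphi$. Choose $\varepsilon>0$ so small that $I(\varphi- \varepsilon)=0$ and $\psi- \varphi+ \varepsilon< \pi$. The Phragm\'{e}n--Lindel\"{o}f principle, in the form of trigonometric convexity of indicators (\cite[Chapter I]{levin}), gives
\[
I(\varphi) \sin(\psi- \varphi+ \varepsilon) \leq I(\varphi- \varepsilon) \sin(\psi- \varphi)+ I(\psi) \sin \varepsilon<0.
\]
This contradiction proves the claim.

Choose $C$ larger than $|\omega|$ for all $\omega \in \mc{B}$. By Lemma \ref{degree} we can write
\[
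h= \sum_{j=1}^m c_j e^{\omega_j z}+ r, \qquad c_j \in \bar{k}^\times, \qquad w(e^{\omega_1 z})< \cdots< w(e^{\omega_m z}) \leq C< w(r).
\]
Set $r_j= h- \sum_{l<j} c_l e^{\omega_l z}$, so that $r_1=h$, $r_{m+1}=r$, and $\omega(r_j)= \omega_j$ for $j \leq m$. If $j \leq m$ and $I_{r_j} \leq \tau$, then $\omega_j \in \mc{B}$ by the claim. Since $c_j$ has polynomial growth on all of $\Sigma$, it follows that $I_{r_{j+1}} \leq \tau$. By induction $I_r \leq \tau$. If $r$ were non-zero, the claim would give $\omega(r) \in \mc{B}$, contrary to $w(r)>C$. So $r=0$.
\end{proof}

\subsection{The cover defined by $h$}
For generic $\varphi$, the group $\Hom(\Lambda_{\Q}, \CC^\times)$ acts on $\Frac \mc{P}$ by differential $\bar{k}$-automorphisms, a character $\chi$ sending $e^{\omega z}$ to $\chi(\omega)e^{\omega z}$. We write $T_{\varphi}$ for the group equipped with this action. It preserves $\mc{K}$, and so maps to $G$, and its fixed field in $\mc{K}$ is $k_{\varphi}$. As $T_{\varphi}$ is divisible, any action of it on a finite set is trivial. We need the following form of Ramis's density theorem (compare \cite[Chapter 8]{vdps}).

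\begin{lemma}\label{dense}
The monodromy $\mu$ and the images of the $T_{\varphi}$, for $\varphi$ generic, generate a Zariski-dense subgroup of $G$.
\end{lemma}
\begin{proof}
By the Galois correspondence, we must show that an element $u \in \mc{K}$ fixed by all of these is rational. It is meromorphic on $\CC^\times$. It lies in every $k_{\varphi}$, so it is holomorphic and of polynomial growth near $\infty$. It is also a quotient of polynomials in $z^{1/N}$ and $\log z$ with coefficients holomorphic at $0$, so it is holomorphic and of moderate growth in a punctured neighborhood of $0$. Hence $u \in \CC(z)$.
\end{proof}

\begin{lemma}\label{etale}
The ring $\mc{S}$ is \'{e}tale over $\mc{R}$ and contains $h$.
\end{lemma}
\begin{proof}
Let $Z_1 \subset \Spec \mc{R}$ be the branch locus of $\mc{S}$, and let $Z_2$ be the image in $\Spec \mc{R}$ of the polar divisor of $h$ on the normal scheme $\Spec \mc{S}$. These are proper closed subsets, and $Z_2$ is a finite union of prime divisors. Both are stable under $\mu$, which preserves $\mc{R}$ and fixes $h$.

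Fix a generic $\varphi$. By Lemma \ref{finite}, $\mc{L}$ is contained in $k'(e^{\omega z}: \omega \in \frac{1}{m}\Lambda)$ for some $m$ and some finite extension $k' \subset \bar{k}$ of $k_{\varphi}$. This field is $T_{\varphi}$-stable and finite over $\mc{K}$. The group $T_{\varphi}$ permutes its finitely many subfields containing $\mc{K}$, and therefore preserves each of them. So $T_{\varphi}$ preserves $\mc{L}$, $\mc{S}$, and $Z_1$. Again by Lemma \ref{finite}, the $T_{\varphi}$-translates of $h$ span a finite-dimensional $\CC$-subspace of $\mc{L}$, and a single non-zero $b \in \mc{R}$ multiplies this subspace into $\mc{S}$. All translates of $Z_2$ then lie in the zero locus of $b$. Each component of $Z_2$ thus has a finite orbit, and is therefore stable.

By Lemma \ref{dense}, the non-zero radical ideal defining $Z_1 \cup Z_2$ is $G$-stable. It is consequently the unit ideal.
\end{proof}

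\begin{prop}\label{holonomic}
The function $h$ is holonomic. Its minimal monic operator $L$ over $\CC(z)$ has coefficients in $\Qb(z)$, and:
\begin{enumerate}
\item all solutions of $L$ lie in $\mc{S}$, and so are meromorphic at every point of $\CC^\times$;
\item $\mc{L}$ is a Picard--Vessiot extension of $\CC(z)$, and if $G'$ is its group, then $\Pi= \ker(G' \to G)$ is finite and solvable;
\item $L$ has at worst a regular singularity at $0$, with rational exponents.
\end{enumerate}
\end{prop}
\begin{proof}
The Lie algebra $\mf{g}$ of $G$ acts on $\mc{R}$ by $\CC(z)$-derivations commuting with $d/dz$. This action extends uniquely to $\mc{L}$, where it still commutes with $d/dz$, and it preserves $\mc{S}$ by \'{e}taleness. Over an algebraic closure of $\CC(z)$, the torsor $\Spec \mc{R}$ becomes $G$, and $\Spec \mc{S}$ becomes the base change of a finite \'{e}tale cover $W \to G$ defined over $\CC$. Up to translation, each component of $W$ is an algebraic group isogenous to $G^0$, on which $\mf{g}$ acts by invariant vector fields. Hence every element of $\mc{S}$ lies in a finite-dimensional $\mf{g}$-stable $\CC$-subspace.

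Let $V \subset \mc{S}$ be the smallest such subspace containing $h$. It is $\mu$-stable, since $\mu$ fixes $h$ and normalizes $\mf{g}$. The coefficients of the monic operator with solution space $V$ are quotients of Wronskian-type determinants in a basis of $V$, so they are killed by $\mf{g}$ and fixed by $\mu$. An element of $\mc{L}$ killed by $\mf{g}$ has its minimal polynomial over $\mc{K}$ defined over $\mc{K}^{G^0}$, and so is algebraic over $\CC(z)$. The coefficients are therefore rational functions. The operator $L$ is a right factor of this one, which proves (1). Applying $\Qb$-linear forms $\CC \to \Qb$ to the coefficients of a linear relation over $\CC[z]$ among the derivatives of $h \in \Qb[[z]]$, we see that $L$ is defined over $\Qb(z)$.

By (1), $\mc{L}$ is generated over $\mc{K}$ by the solutions of $L$, so it is a Picard--Vessiot extension of $\CC(z)$, and $\Pi= \Gal(\mc{L}/\mc{K})$ is finite. The finite normal subgroup $\Pi \cap G'^0$ of the connected group $G'^0$ is central in it. The quotient $G'/G'^0$ is the Galois group of the algebraic closure of $\CC(z)$ in $\mc{L}$, and this is generated by $\mu$ (see \S \ref{notation}). This proves (2).

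Elements of $\mc{S}$, being integral over $\mc{R}$, have moderate growth at $0$, so Fuchs's criterion applies to $L$. The image of $\mu$ in $G$ is quasi-unipotent, hence so is its image in $G'$. This proves (3).
\end{proof}

\section{Lifting}\label{lifting}
It remains to bound the conjugates and the denominators of the coefficients of $h$. We do this in \S \ref{denominators}, and we give the applications in \S \ref{applications}.

\subsection{Radii and denominators}\label{denominators}
Let $K$ be a number field over which all the systems and holonomic series under discussion are defined. For a finite place $v$ above $p$, normalize $|p|_v=1/p$, and set $d_v= [K_v: \Q_p]/[K:\Q]$ and $\pi_v= p^{-1/(p-1)}$. If $s_p(j)$ is the sum of the base-$p$ digits of $j \geq 1$, then
\begin{equation}\label{factorial}
1 \leq |j!|_v \pi_v^{-j}= p^{s_p(j)/(p-1)} \leq \min\left(pj, \, p^{j/(p-1)}\right).
\end{equation}
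Let $\|\cdot\|_v$ be the Gauss norm of radius $\pi_v$ on $K(z)$, given on polynomials by $\|\sum c_j z^j\|_v= \max |c_j|_v \pi_v^j$. The norm of a matrix is the maximum of the norms of its entries.

Consider any system $\theta Y= BY$ with $B \in M_n(K(z))$. Define $B_m \in M_n(K(z))$ by $z^mY^{(m)}/m!= \binom{\theta}{m}Y= B_mY$, so that
\begin{equation}\label{recursion}
B_0=1, \qquad (m+1)B_{m+1}= \theta B_m+ B_m(B-m).
\end{equation}
On row vectors set $\nabla u= \theta u+ uB$, so that $\theta(uY)= (\nabla u)Y$. The Leibniz rule gives
\begin{equation}\label{leibniz}
\binom{\nabla}{m}u= \sum_{l=0}^m \frac{z^l u^{(l)}}{l!} B_{m-l}.
\end{equation}
\begin{defn}
Set
\[
\rho_v(B)= \max\Big(0, \limsup_{m \to \infty} \frac{1}{m} \log \|B_m\|_v\Big),
\]
which is finite by (\ref{recursion}). We say that $B$ has \textit{finite global radius} if $\sum_v d_v \rho_v(B)< \infty$.
\end{defn}
This is Bombieri's condition, taken at radius $\pi_v$ instead of radius $1$. To interpret it, extend $v$ to $\Qb$, and choose a complete algebraically closed field $\Omega_v \supset \Qb$ containing a point $t$ with $|t-c|_v= \max(\pi_v, |c|_v)$ for all $c \in \Qb$. Non-zero elements of $\Qb(z)$ have no zeros or poles in the disc $|z-t|_v< \pi_v$, and $\|u\|_v= |u(t)|_v$. Thus $\pi_v e^{-\rho_v(B)}$ is the minimum of $\pi_v$ and the radius of convergence of the fundamental matrix $\sum_m B_m(t) \left((z-t)/t\right)^m$.

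\begin{lemma}\label{toradius}
The admissible system $A$ has finite global radius.
\end{lemma}
\begin{proof}
Take $B=A$, and set $b_v(M)= \max_{m \leq M} \|B_m\|_v \geq 1$. The operator $\partial= z^{-1}\nabla$ on $K(z)^n$ satisfies $z^m \partial^m/m!= \binom{\nabla}{m}$. By (\ref{factorial}) and (\ref{leibniz}), the operator norm of $\partial^M$ is at most $pM b_v(M)$, while $\|B_m\|_v$ is at most the operator norm of $\partial^m$. Since operator norms are submultiplicative,
\begin{equation}\label{liminf}
\rho_v(A) \leq \liminf_{M \to \infty} \frac{1}{M} \log b_v(M).
\end{equation}

In the notation of Definition \ref{admissible}, write $F= \sum F_j z^j/j!$ and $z^aF^{-1}= \sum F^*_l z^l/l!$. Then
\[
z^a B_m= \bigg( \sum_j F_j \binom{j+\Gamma}{m} \frac{z^j}{j!} \bigg) \bigg( \sum_l F^*_l \frac{z^l}{l!} \bigg).
\]
By (\ref{recursion}) the left side is a polynomial of degree at most $m \deg A+a$, so only indices $j, l$ up to this bound matter. The matrices $\binom{j+\Gamma}{m}$, for $j \in \Z$ and $m \leq M$, have a common denominator at most $C^M$. Indeed, Vandermonde's identity reduces this to the case of a scalar $x \in \frac{1}{N}\Z$, where $N^{2m}\binom{x}{m} \in \Z$, and the case of a nilpotent Jordan block $x$, where $\binom{x}{m}= \pm \frac{x}{m}\prod_{0<l<m}(1- \frac{x}{l})$ has denominator dividing $\mathrm{lcm}(1, \ldots, m)^{n}$. Since $F$ and $z^aF^{-1}$ have entries in $\EE$, and $\|z^j/j!\|_v \leq 1$, there is a positive integer $D_M \leq C^M$ such that $b_v(M) \leq \pi_v^{-a}|D_M|_v^{-1}$ for all $v$. Now (\ref{liminf}) and the product formula give $\sum_{v \in P} d_v \rho_v(A) \leq \log C$ for every finite set $P$ of finite places.
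\end{proof}

Let $\theta Y= A_L Y$ be the companion system of $L$, of which ${}^t(h, \theta h, \theta^2 h, \ldots)$ is a solution, and let $A_L^\vee= -{}^t\!A_L$ define the dual system. We can now pass from $\mc{K}$ to its cover $\mc{L}$.
\begin{lemma}\label{liftradius}
If $v$ does not divide $\#\Pi$, then $\rho_v(A_L^\vee) \leq \rho_v(A)$. In particular, $A_L^\vee$ has finite global radius.
\end{lemma}
\begin{proof}
Let $\mc{R}_0 \subset \mc{S}_0$ be the Picard--Vessiot rings over $\Qb(z)$ of $A$ and of $A \oplus A_L$. By Proposition \ref{holonomic}(2), $\Spec \mc{S}_0 \to \Spec \mc{R}_0$ is a torsor under the finite solvable group $\Pi$. Extend the map $\Qb(z) \to \Omega_v$, $z \mapsto t$, to a homomorphism $x \colon \mc{S}_0 \to \Omega_v$, and form the homomorphism of differential rings
\[
\iota \colon \mc{S}_0 \to \Omega_v[[z-t]], \qquad \iota(s)= \sum_m x(s^{(m)}) \frac{(z-t)^m}{m!}.
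\]
Let $\mc{T} \subset \Omega_v[[z-t]]$ be the Tate algebra of a closed disc about $t$ whose radius lies in $|\Omega_v^\times|$ and is less than $\pi_v e^{-\rho_v(A)}$. The image under $\iota$ of a fundamental matrix of $A$ converges on this disc. Its determinant has no zero there, as it solves a first-order equation without singularities. Thus $\iota(\mc{R}_0) \subset \mc{T}$.

The ring $\mc{T}$ is a principal ideal domain, and each of its units has the form $c(1+y)$ with $c \in \Omega_v^\times$ and $y$ of supremum norm less than one. For $m$ prime to $p$ all units are therefore $m^{th}$ powers, and $H^1_{\text{\'{e}t}}(\Spec \mc{T}, \Z/m)=0$ by Kummer theory. By induction on the order, every torsor over $\mc{T}$ under a solvable group of order prime to $p$ is trivial. So $\mc{S}_0 \otimes_{\mc{R}_0} \mc{T}$ is a product of copies of $\mc{T}$, and the $\mc{T}$-algebra map from it to the domain $\Omega_v[[z-t]]$ factors through one of them. Hence $\iota(\mc{S}_0) \subset \mc{T}$. As $A_L^\vee$ has a fundamental matrix with entries in $\mc{S}_0$, the inequality follows.
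\end{proof}

The following converse to Lemma \ref{toradius} allows singularities in $\CC^\times$, which $L$ may well have.
\begin{lemma}\label{fromradius}
Let $B \in M_n(K(z))$ have finite global radius. Assume that $B$ has no pole at $0$ and that $B(0)$ has rational eigenvalues. If $u= \sum u_j z^j/j! \in K[[z]]^n$ is a row vector with $\nabla u=0$, then $u_0, \ldots, u_M$ have a common denominator at most $C^{M+1}$.
\end{lemma}
\begin{proof}
Write $B_m= \sum_j B_{m,j}z^j/j!$. We first claim that the $B_{m,j}$ with $m, j \leq M$ have a common denominator at most $C^{M+1}$. It suffices to show that $\sum_v d_v x_v= O(M)$, where $x_v= \max_{m,j \leq M} \log |B_{m,j}|_v \geq 0$. We use the theorem of Dwork and Robba (\cite{dwork-robba}; see \cite[Theorem IV.3.2]{dgs}), which in our notation gives, for $m \geq 1$,
\[
\|B_m\|_v \leq e^{m \rho_v(B)} \, p^{(n-1)\lfloor \log_p m \rfloor} \max_{l<n} \|B_l\|_v.
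\]
Write $B= B'/q$ with $B' \in M_n(K[z])$, $q \in K[z]$, and $q(0)=1$. Let $P$ be the finite set of finite places that are ramified over $\Q$, or divide $n!$, or at which $B'$ or $q$ is not integral. For $v \in P$, applying (\ref{recursion}) on a small disc about $0$ gives $x_v= O(M)$.

For $v \notin P$ we have $\|B_l\|_v \leq 1$ for $l<n$, and $|B_{m,j}|_v \leq |j!|_v \pi_v^{-j} \|B_m\|_v$ because $q$ has no zero in the open unit disc. If $p \leq 2M+1$, then (\ref{factorial}) gives
\[
x_v \leq M \rho_v(B)+ n \log M+ \log (2M+1).
\]
There are $O(M/\log M)$ such primes, so these places contribute $O(M)$. If $p> 2M+1$, we get instead $x_v \leq M \rho_v(B)+ \frac{1}{2} \log p$. But $v$ is unramified, so $x_v$ is either zero or at least $\log p$. In both cases $x_v \leq 2M\rho_v(B)$, and these places too contribute $O(M)$. This proves the claim.

Let $\chi$ be the characteristic polynomial of $B(0)$. Choose $j_0 \geq 1$ such that $\chi(-j) \neq 0$ for all $j \geq j_0$, and let $\tilde{u}$ be the truncation of $u$ modulo $z^{j_0}$. For $M \geq j_0$ set
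\[
Q_M(X)= \prod_{j=j_0}^M \frac{\chi(X-j)}{\chi(-j)}= \prod_{\alpha} \binom{X-j_0-\alpha}{M-j_0+1} \binom{-j_0-\alpha}{M-j_0+1}^{-1},
\]
where $\alpha$ runs over the roots of $\chi$, with multiplicity. By Cayley--Hamilton, $\chi(\nabla-j)$ maps $z^jK[[z]]^n$ into $z^{j+1}K[[z]]^n$. Hence $Q_M(\nabla)(u- \tilde{u})$ is divisible by $z^{M+1}$. As $Q_M(0)=1$, this says that
\[
u \equiv Q_M(\nabla) \tilde{u} \pmod{z^{M+1}}.
\]
Each $\alpha$ is rational, so the first binomial coefficient above has a denominator at most $C^M$ that is common to all $X \in \Z$, and the second is a non-zero rational number with numerator and denominator at most $C^M$. Thus $D Q_M$ is integer-valued on $\Z$ for some positive integer $D \leq C^M$, and so is a $\Z$-linear combination of the $\binom{X}{m}$ with $m \leq nM$. The series $\sum c_j z^j/j!$ with integral $c_j$ form a ring, and $\tilde{u}$ is a fixed vector of polynomials. The lemma therefore follows from (\ref{leibniz}) and the claim, applied with $nM$ in place of $M$.
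\end{proof}

We need one more result from the literature, due to Beukers (\cite[Proposition 4.1]{beukers}): if $f \in \EE$ vanishes at $\xi \in \Qb^\times$, then $f/(z-\xi) \in \EE$.

\begin{thm}[Theorem \ref{mainintro}]\label{main}
The function $h$ is an $E$-function.
\end{thm}
\begin{proof}
By Proposition \ref{holonomic}(3), $A_L^\vee$ has no pole at $0$, and its value there has rational eigenvalues. The row vector $u=(h, \theta h, \ldots)$ satisfies $\theta u+ uA_L^\vee=0$. Lemmas \ref{liftradius} and \ref{fromradius} then show that $h$ satisfies the denominator condition in the definition of an $E$-function.

By Proposition \ref{holonomic}(1), there is an integer $e \geq 0$ such that at each non-zero singular point $\xi$, the operator $L$ has a basis of solutions in $(z-\xi)^{-e}\CC[[z-\xi]]$, and hence one in $(z-\xi)^{-e}\Qb[[z-\xi]]$. Let $q= \prod_{\xi}(z-\xi)^e$, and let $\sigma \in \Gal(\Qb/\Q)$. The operator $L^{\sigma}$ has a basis of formal solutions in $(z- \sigma\xi)^{-e}\Qb[[z- \sigma \xi]]$. So $\sigma \xi$ is a regular singular point, and these solutions converge. Likewise $h^\sigma$ converges near the regular singular point $0$. It follows that $(qh)^{\sigma}$ continues holomorphically along every ray from the origin, and so is entire. It is algebraic over $\EE$, by the conjugate of (\ref{algeq}), and therefore has exponential type, as we saw in \S \ref{holonomy}. The coefficients of $qh$ lie in a number field, so there are only finitely many series $(qh)^\sigma$ to consider. We conclude that $qh \in \EE$. Since $h$ is entire, repeated application of Beukers's result gives $h \in \EE$.
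\end{proof}

\subsection{Central isogenies and common divisors}\label{applications}
Call $\theta Y= BY$, with $B \in M_n(\Qb[z, 1/z])$, an \textit{$E$-system} if it has a fundamental matrix $Fz^{\Gamma}$ with $F \in \GL_n(\EE[1/z])$ and with $\Gamma \in M_n(\Qb)$ having rational eigenvalues. Admissible systems are examples.

\begin{cor}\label{isogeny}
Let $\widetilde{G} \to G$ be a central isogeny of connected linear algebraic groups over $\Qb$, with $G \subset \GL_n$. Let $B \in \Lie(G) \otimes \Qb[z, 1/z]= \Lie(\widetilde{G}) \otimes \Qb[z,1/z]$, and assume that $\theta Y=BY$ is an $E$-system. Then $\theta Y= dr(B)Y$ is an $E$-system for every representation $r \colon \widetilde{G} \to \GL_m$ over $\Qb$.
\end{cor}
\begin{proof}
Let $\widetilde{Y}$ be a holomorphic $\widetilde{G}(\CC)$-valued solution of $\theta \widetilde{Y} \cdot \widetilde{Y}^{-1}=B$ on the Riemann surface of $\log z$. Its image $Y$ in $G(\CC)$ is a fundamental matrix of the given system. The entries of the fundamental matrix $r(\widetilde{Y})$ are integral over $\CC[Y, \det Y^{-1}]$, so they have moderate growth at $0$. The monodromy of $\widetilde{Y}$ is quasi-unipotent, since its image in $G$ is. The new system is thus regular singular at $0$ with rational exponents, and it has a fundamental matrix $F_1 z^{\Gamma_1}$ with $F_1 \in \GL_m(\Qb((z)))$ and with $\Gamma_1 \in M_m(\Qb)$ having rational eigenvalues. Both $F_1$ and $F_1^{-1}$ are holomorphic on $\CC^\times$.

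Each entry $y$ of these two matrices satisfies a non-trivial algebraic equation over $(\CC \otimes_{\Qb} \EE)[\log z]$. As $y \in \Qb((z))$, we may take the coefficient of a suitable power of $\log z$ and apply a suitable $\Qb$-linear form $\CC \to \Qb$, obtaining a non-trivial equation over $\EE$. By Theorem \ref{mainintro}, $y \in \EE[1/z]$.
\end{proof}

The ring $\EE$ is not factorial, since $e^z-1$ is divisible by $e^{z/m}-1$ for every $m$. Nevertheless:
\begin{cor}\label{gcd}
Any two non-zero $E$-functions have a greatest common divisor in $\EE$. In particular, every irreducible element of $\EE$ is prime.
\end{cor}
\begin{proof}
Let $f$ and $g$ be the two functions. By the Siegel--Shidlovskii theorem (see \cite{beukers}), a non-zero $E$-function has only finitely many algebraic zeros. Choose an admissible system whose Picard--Vessiot ring over $\Qb(z)$,
\[
\mc{R}_0= \Qb(z)[Fz^{\Gamma}, \det(Fz^{\Gamma})^{-1}] \subset \Qb(z) \cdot \EE[z^{1/N}, \log z] \subset \Qb((z^{1/N}))[\log z],
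\]
contains $f$ and $g$. Let $I$ be the double dual of the ideal $(f,g)$; it is invertible because $\mc{R}_0$ is regular. Over a finite extension of $\Qb(z)$, the torsor $\Spec \mc{R}_0$ becomes a disjoint union of copies of a connected linear algebraic group, whose Picard group is finite (\cite[Lemme 6.9]{sansuc}). Taking norms, we see that $\Pic(\mc{R}_0)$ is torsion. So $I^m= (u)$ for some $m \geq 1$.

The differential automorphisms $\log z \mapsto \log z+1$ and $z^{1/N} \mapsto e^{2\pi i/N}z^{1/N}$ of $\Qb((z^{1/N}))[\log z]$ preserve $\mc{R}_0$ and $I$. The first multiplies $u$ by a unit, which must lie in $\Qb((z^{1/N}))$. Comparing leading coefficients in $\log z$ shows that this unit is $1$, so $u$ does not involve $\log z$. Replacing $u$ by the product of its $N$ conjugates under the second, and $m$ by $mN$, we may assume $u \in \Qb(z) \cdot \EE$. Multiplying by a rational function, we may further assume that $u$ has no algebraic zeros or poles.

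For transcendental $\xi \in \CC$, a choice of $\log \xi$ gives a homomorphism from $\mc{R}_0$ to the discrete valuation ring of holomorphic germs at $\xi$. From $I^m=(u)$ and $f, g \in I$ we deduce that $\frac{1}{m}\ord_{\xi}u$ is an integer, at most $\min(\ord_\xi f, \ord_\xi g)$. Hence $u$ has an entire $m^{th}$ root $\delta_0$, and $\delta_0 \in \EE$ by Theorem \ref{mainintro}. Let $\delta= q\delta_0$, where $q \in \Qb[z]$ vanishes to order $\min(\ord_\xi f, \ord_\xi g)$ at each algebraic $\xi$. By Corollary \ref{introcor}, $\delta$ divides $f$ and $g$ in $\EE$.

Suppose that $c \in \EE$ also divides both. Enlarge the system so that its Picard--Vessiot ring $\mc{R}_1 \supset \mc{R}_0$ contains $c$, $f/c$, and $g/c$. The map $\Spec \mc{R}_1 \to \Spec \mc{R}_0$ is flat, being geometrically a surjection of algebraic groups, so $I\mc{R}_1$ is the double dual of $(f,g)\mc{R}_1$. It is therefore contained in $c\mc{R}_1$, and $u \in c^m \mc{R}_1$. This gives $\ord_\xi c \leq \ord_\xi \delta$ for transcendental $\xi$, and the same holds for algebraic $\xi$ by the choice of $q$. So $c$ divides $\delta$, again by Corollary \ref{introcor}. The last assertion holds in any domain with greatest common divisors.
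\end{proof}

\begin{rmk}
In view of Corollary \ref{gcd}, the remaining part of Jossen's conjecture says exactly that two $E$-functions whose greatest common divisor is a unit have no common zero.
\end{rmk}

\end{document}
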